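\documentclass[11pt,a4paper]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\bS{\mathbb{S}}
\def\CP{\mathbb{CP}}
\def\THH{\mathsf{THH}}
\def\TR{\mathsf{TR}}
\def\Fib{\mathsf{Fib}}
\def\Hom{\mathsf{Hom}}
\def\Map{\mathsf{Map}}
\def\can{\mathsf{can}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\bR{\bar{R}}
\def\ra{\rightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}
\title[Twisted Loday constructions and telescopic spheres]
{Twisted Loday constructions and the rational homotopy of telescopic spheres}
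\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We twist the equivariant Loday construction of Lindenstrauss, Richter and Zou
by an Adams operation and use it to detect elements in telescopic spheres. For
every prime $p$, every height $h \geq 2$ and every odd $q>0$, the $q$th
homotopy group of the $T(h)$-local sphere contains torsion elements of
arbitrarily large order, and its rationalization has uncountable dimension over
$\Q_p$. The corresponding group of the $K(h)$-local sphere is rationally
trivial, so the telescope conjecture fails even rationally.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares the rational homotopy groups of the two localizations
$\bS_{T(h)}$ and $\bS_{K(h)}$ of the sphere spectrum at a prime $p$ and a height
$h$. Ravenel's telescope conjecture \cite{rav} predicted that the map
$\bS_{T(h)} \ra \bS_{K(h)}$ is an equivalence, and Burklund, Hahn, Levy and
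Schlank disproved this for all $h \geq 2$ \cite{bhls}. The target is understood
rationally: Barthel, Schlank, Stapleton and Weinstein showed \cite{bssw} that
$\Q \otimes \pi_*\bS_{K(h)}$ is an exterior algebra over $\Q_p$ on classes of
degrees $-1,-3,\ldots,1-2h$. This leaves the question whether the source has the
same rational homotopy groups. We prove that it does not. For all $p$, all
$h \geq 2$ and all odd $q > 0$ the vector space $\Q \otimes \pi_q\bS_{T(h)}$ has
uncountable dimension over $\Q_p$ (Corollary \ref{cor:rational}). We pull back
classes in the image of the circle transfer along characters of the higher
cyclotomic extensions of $\bS_{T(h)}$, and we show that the resulting torsion
elements have unbounded order.

Our main tool comes from the work of Lindenstrauss, Richter and Zou \cite{lrz},
who use norms to tensor an equivariant ring with a simplicial $G$-set. For a
circle with rotation action they obtain a cyclic nerve of norms whose last face
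map combines a cyclic permutation with the action on the coefficients. The same
formula makes sense for an automorphism of infinite order. Applied to an Adams
operation, it produces rings on which rotating the circle corresponds to the
Galois action on the cyclotomic tower.

The closest earlier work is \cite{bhls}. From there we take the use of Adams
operations together with cyclotomic redshift \cite{bmcsy}, and the principle
that the boundedness theorem of Hahn and Wilson \cite{hw} survives a small
twist. The asymptotic constancy theorem of \cite{bhls} has finite coefficients,
and it holds at a stage of the cyclotomic tower that depends on these
coefficients, so it does not give rational information about the sphere. We use
neither that theorem nor the failure of the telescope conjecture. The same
authors, together with Carmeli and Yanovski, have announced that some homotopy
group of $\bS_{T(h)}$ is not finitely generated over $\Z_p$. Our result implies
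this in every positive odd degree.

We define the twisted Loday construction in Section \ref{sec:def} and study it
for connective Lubin--Tate theory $e$ of height $n = h-1$ in Section
\ref{sec:lt}. In Section \ref{sec:limit} we let the order of the rotation tend
to infinity. The twist disappears in the limit, and we deduce a uniform bound for
the twisted versions of $\TR$. Section \ref{sec:tate} shows that the
$K(n)$-localization of $\THH(e)^{tC_p}$ has rank two over Lubin--Tate theory and
that it detects the circle transfer. In Section \ref{sec:main} we map the
cyclotomic tower of $\bS_{T(h)}$ to this ring and prove the main results.

\section{Definition and basic properties} \label{sec:def}

We work in the $\infty$-category of spectra. All group actions are Borel
actions, and rings are $E_\infty$-rings unless we specify otherwise. We call a
spectrum with an action \emph{unital} if it comes with an equivariant map from
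the sphere $\bS$ with trivial action. We write $\T = \R/\Z$ and identify
$\T/C_p$ with $\T$ by multiplication by $p$.

\subsection{The twisted circle}
Let $\rho \colon \Gamma \ra G$ be a surjection of abelian Lie groups, possibly
discrete. Restriction from $G$-rings to $\Gamma$-rings has a left adjoint
$\rho_!$. It is given by the colimit in rings over the classifying space of the
kernel, so it commutes with base change in $G$. For instance,
$\R \times \Z \ra \T \times \Z$ sends a ring $B$ with $\Z$-action to $\THH(B)$
with its $\T \times \Z$-action.

\begin{defn}
Let $B$ be a ring with a $\Z$-action generated by $\psi$. The \emph{twisted
Loday construction} $\cL_m(B)$ is the $\Z/p^m$-ring $\rho_!B$, where $\rho$ is
the projection $\Z \ra \Z/p^m$.
\end{defn}

By its universal property, $\cL_m(B)$ is the coequalizer of two automorphisms of
the norm $B^{\otimes p^m}$, the cyclic permutation $\sigma$ and
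$\psi^{\otimes p^m}$. It is therefore the realization of a cyclic nerve
$[q] \mapsto (B^{\otimes p^m})^{\otimes (q+1)}$ whose last face is twisted by
$\sigma^{-1}\psi^{\otimes p^m}$. If the action factors through $\Z/p^m$, this is
the Borel version of the Loday construction for the circle with rotation action
\cite[Remark 2.5 and \S 7.1]{lrz}. In general the underlying ring is
$\THH(B;B_\gamma)$, where $B_\gamma$ is the bimodule $B$ with one action twisted
by $\gamma = \psi^{p^m}$.

\subsection{Frobenius maps}
Assume that $C_p \subset G$ and let $\bar\rho \colon \Gamma \ra G/C_p$ be the
composite. The unit $B \ra \rho_!B$ extends to a $\Gamma \times C_p$-equivariant
ring map $B^{\otimes p} \ra \rho_!B$. The Tate diagonal
$B \ra (B^{\otimes p})^{tC_p}$ then yields a map of $\Gamma$-rings
$B \ra (\rho_!B)^{tC_p}$. Its adjoint is a map of $G/C_p$-rings
\begin{equation} \label{eq:frob}
\varphi \colon \bar\rho_!B \ra (\rho_!B)^{tC_p}.
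\end{equation}
This is natural in $B$ and for maps from $\rho$ to $\rho'$ that are the identity
on $C_p$. For $\THH(B)$ it is the cyclotomic Frobenius \cite[\S IV.2]{ns}. For
$\Z \ra \Z/p^{m+1}$ we get a map of $\Z/p^m$-rings
\begin{equation} \label{eq:frobm}
\varphi \colon \cL_m(B) \ra \cL_{m+1}(B)^{tC_p}.
\end{equation}

For any $B$-bimodule $M$ the Tate diagonals of $B$ and $M$ induce a map
\[ \varphi_M \colon \THH(B;M) \ra \THH(B;M^{\otimes_B p})^{tC_p}. \]
It is natural in the pair $(B,M)$, and its source and target are exact in $M$
\cite{lm,kmn}. We denote its fiber by $\Fib(B;M)$. By base change, the
restriction of $\cL_{m+1}(B)$ to $C_p$ is the coequalizer of $\sigma$ and
$\gamma^{\otimes p}$ on $B^{\otimes p}$, which is
$\THH(B;B_\gamma^{\otimes_B p})$. In this description \eqref{eq:frobm} is induced
by the same Tate diagonals, so its underlying map is $\varphi_{B_\gamma}$.

If $B'$ is a $B$-algebra, then the map of pairs
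$(B,B') \ra (B',B' \otimes_B B')$ induces equivalences on the source and the
target of $\varphi$, because it identifies two descriptions of a cyclic tensor
product of copies of $B'$ over $B$. In particular,
\begin{equation} \label{eq:basechange}
\THH(B;B') \simeq \THH(B';B' \otimes_B B') \quad \text{and} \quad
\Fib(B;B') \simeq \Fib(B';B' \otimes_B B').
\end{equation}

\subsection{The trace}
The following is a form of $\TR$ with coefficients \cite{lm,kmn} that remembers
a residual action.

\begin{defn}
Fix $m$ and put $H_r = p^m\Z/p^r\Z$ for $r \geq m$. The $\Z/p^m$-spectrum
$\TR_m(B)$ is the fiber of
\[ \varphi - \can \colon \prod_{r \geq m} \cL_r(B)^{hH_r} \ra
   \prod_{r \geq m} \big(\cL_{r+1}(B)^{tC_p}\big)^{hH_r}, \]
where $\can$ is induced by the maps $\cL_{r+1}(B)^{hC_p} \ra \cL_{r+1}(B)^{tC_p}$.
\end{defn}

\begin{lem} \label{lem:trace}
If $B$ is connective and its action factors through $\Z/p^m$, then there are
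$\Z/p^m$-equivariant maps $K(B) \ra \TR_m(B) \ra \cL_m(B)$ with unital composite.
The second map is the projection to the factor $r=m$.
\end{lem}

\begin{proof}
For $r \geq m$ the assignment $1 \mapsto (p^{-r},1)$ exhibits $\Z \ra \Z/p^r$ as
a base change of $\R \times \Z/p^m \ra \T \times \Z/p^m$. Hence $\cL_r(B)$ is the
restriction of $\THH(B)$ along $\Z/p^r \ra \T \times \Z/p^m$. By naturality of
\eqref{eq:frob} this identifies \eqref{eq:frobm} with the cyclotomic Frobenius.
Restricting from $\T$ to the subgroups $H_r$ therefore maps the fiber of
$\varphi - \can \colon \THH(B)^{h\T} \ra (\THH(B)^{tC_p})^{h\T}$ equivariantly to
$\TR_m(B)$. We precompose with the cyclotomic trace.
\end{proof}

\section{Calculations with Lubin--Tate coefficients} \label{sec:lt}

Fix $n \geq 1$ and let $E$ be the Lubin--Tate theory of the Honda formal group
of height $n$ over $k = \F_{p^{2n}}$. Its connective cover $e$ has
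\[ \pi_*e = R[u], \qquad R = W(k)[[u_1,\ldots,u_{n-1}]], \qquad |u| = 2. \]
We write $E^0(\CP^\infty) = R[[x]]$. Put $\ell = 1+2p$. We let $\Z$ act on $E$
and $e$ through the central element $\psi$ of the stabilizer group which acts
trivially on $R$ and satisfies $\psi(u) = \ell u$ and $\psi(x) = [\ell](x)$. We
abbreviate
\[ X_m = \cL_m(e), \qquad A = \THH(e)^\wedge_p. \]

Let $\bR = R/p$ and $\kappa = e/(p,u_1,\ldots,u_{n-1})$. The $e$-modules $\bR$,
$\kappa$ and $k$ are perfect. An $e$-module $M$ is $K(n)$-acyclic if and only if
$M \otimes_e \kappa[u^{-1}] = 0$. We call $M$ \emph{complete} if it is complete
for the ideal $(p,u_1,\ldots,u_{n-1},u)$. Since the ring map $e \ra \bR$ is
$\psi$-invariant in a unique way, we have canonical equivalences
\begin{equation} \label{eq:reduction}
X_m \otimes_e \bR \simeq A \otimes_e \bR \simeq \THH(\bR;\bR \otimes_e \bR).
\end{equation}
The Postnikov filtration of $\bR \otimes_e \bR$ gives this ring a finite
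multiplicative filtration whose quotients are shifts of $\THH(\bR)$.

We also fix a generalized Moore spectrum $V$ of type $n+2$ with an $E_2$-ring
structure. It exists by \cite{burklund}, it is connective, and $\pi_0V$ is a
cyclic $p$-group. All groups act trivially on $V$.

\begin{lem} \label{lem:complete}
The $e$-modules $A$ and $A^{tC_p}$ are complete, and the homotopy groups of
$A \otimes_e k$ are finite.
\end{lem}

\begin{proof}
The homotopy groups of $\THH(\bR)$ are finitely generated over $\bR$, because
$\bR$ is Noetherian and $F$-finite \cite{dm}. By \eqref{eq:reduction} the same
holds for $A \otimes_e \bR$. This gives the last claim. It also shows that $A$ is
complete, because $A$ is $p$-complete and connective. Finally, $A^{tC_p}$ is the
limit of the spectra $(\tau_{\leq i}A)^{tC_p}$ \cite[Lemma I.2.6]{ns}. The
homotopy groups of the layers are the modules $(\pi_iA)/p$ and $(\pi_iA)[p]$. On
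these $u$ acts by zero and $R$ acts through the Frobenius of $\bR$, so the layers
are complete.
\end{proof}

\subsection{The Segal conjecture}

\begin{prop} \label{prop:segal}
There is an integer $b$ such that the fibers of
\[ \varphi \colon A \otimes V \ra A^{tC_p} \otimes V \quad \text{and} \quad
   \varphi \colon X_m \otimes V \ra X_{m+1}^{tC_p} \otimes V \]
have no homotopy in degrees $\geq b$, for all $m$.
\end{prop}

\begin{proof}
The ring $R$ is regular, excellent and $p$-torsion free, and $R/p$ is
$F$-finite. For such rings $\Fib(R;R)/p$ is bounded above
\cite[\S 5]{mathew}. The bimodule $R \otimes_e R$ is an extension of $R$ by
$\Sigma^3R$. Hence $\Fib(e;\bR) \simeq \Fib(e;R)/p$ is bounded above by
\eqref{eq:basechange}. As $\bR$ is regular, exactness gives the same conclusion
for every finitely generated $R$-module that is killed by a power of $p$, viewed
as a symmetric bimodule.

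The fibers in question are $\Fib(e;e_\gamma \otimes V)$ for $\gamma = 1$ and
$\gamma = \psi^{p^m}$. Since $E \otimes V = 0$, the finitely generated
$R[u]$-module $\pi_*(e \otimes V)$ is killed by a power of $u$. So
$e_\gamma \otimes V$ has a finite Postnikov tower. Its layers are symmetric
bimodules of the above kind, because $\gamma$ acts trivially on $R$, and they do
not depend on $\gamma$.
\end{proof}

\subsection{Euler classes and B\"okstedt classes}
We write $\lambda$ for the projection $\T \times \Z \ra \T$ and for the character
$1 \mapsto p^{-m}$ of $\Z/p^m$, and $a \colon S^0 \ra S^\lambda$ for the
corresponding Euler class. Let $H$ be a subgroup of one of these groups. For a
unital $H$-spectrum $Z$ we say that \emph{$a^d = 0$ in $Z$} if
$a^d \otimes 1 \colon \bS \ra S^{d\lambda} \otimes Z$ is equivariantly null. For
any $H$-spectrum $Z$ we put
\[ Z^{hH}/a^r = F(S(r\lambda)_+,Z)^{hH}. \]
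This is the cofiber of $a^r \colon (S^{-r\lambda} \otimes Z)^{hH} \ra Z^{hH}$.

\begin{lem} \label{lem:nilpotent}
There is a $d \geq 1$ such that $a^d = 0$ in the $\T \times \Z$-spectrum
$A^{tC_p} \otimes V$.
\end{lem}

\begin{proof}
Hahn and Wilson construct an $E_3$-form of $BP\langle n\rangle$ for which
$\TR(BP\langle n\rangle) \otimes V$ is bounded \cite[Theorem G]{hw}. This
$\T$-spectrum is a finite extension of shifted $\F_p$-vector spaces, on each of
which the Euler class of the character $p\lambda$ is null. So a power of this
Euler class is null on it. The unit of $\THH$ factors equivariantly through
$\TR$, and $p\lambda$ is the standard character of $\T/C_p$. Hence a power of $a$
is zero in the $\T$-spectrum $\THH(BP\langle n\rangle)^{tC_p} \otimes V$.

Let $e'$ be connective Lubin--Tate theory over $k' = \bar\F_p$. There is an
$E_1$-ring map $BP\langle n\rangle \ra e'$ \cite[\S 5]{bhls}. The spherical Witt
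vectors of a perfect field agree $p$-adically with their $\THH$, so we have a
$\T$-equivariant map of $A$-algebras
\[ A \otimes_{\bS_{W(k)}} \bS_{W(k')} \ra \THH(e')^\wedge_p. \]
By \eqref{eq:basechange} it is an equivalence after applying $- \otimes_e k$, and
hence after completion. Now $\bS_{W(k)}$ is a module retract of $\bS_{W(k')}$ and
$A$ is complete. We obtain unital $\T$-equivariant maps
$\THH(BP\langle n\rangle) \ra \THH(e') \ra A$, so a power of $a$ is zero in the
$\T$-spectrum $A^{tC_p} \otimes V$. Its square is zero
$\T \times \Z$-equivariantly, because $B\Z$ is one-dimensional.
\end{proof}

We fix $b$ and $d$ from now on. Let $\mu_0 \in \pi_2\THH(\F_p)$ be B\"okstedt's
generator. By a \emph{B\"okstedt class} in $A \otimes V$ or $X_m \otimes V$ we
mean a homotopy class whose image in $\THH(\bR) \otimes V$ is $\mu_0^r \otimes 1$
for some $r > 0$. Compare \cite[\S 2]{bhls}.

\begin{lem} \label{lem:unit}
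The map $\varphi$ sends B\"okstedt classes to units.
\end{lem}

\begin{proof}
Let $Z$ be $A \otimes V$ or $X_{m+1} \otimes V$. The Postnikov tower of $Z$,
refined by powers of $p$, gives a complete filtration of $Z^{tC_p}$ by modules
whose quotients are modules over $\bR^{tC_p}$. So it suffices to show that the
class becomes a unit in $\bR^{tC_p}$. This follows from naturality, since
$\varphi(\mu_0)$ is a unit in $\THH(\F_p)^{tC_p}$ \cite[\S IV.4]{ns}.
\end{proof}

\begin{lem} \label{lem:mu}
There is a class $\mu$ in $(A \otimes V)^{h(\T \times \Z)}/a^{d+1}$ which lifts a
B\"okstedt class and satisfies $a^d\mu = 0$ in
$(S^{d\lambda} \otimes A \otimes V)^{h(\T \times \Z)}/a^{d+1}$.
\end{lem}

\begin{proof}
Consider an $E_2$-ring with a finite multiplicative filtration in which $p$ is
nilpotent. The map to the zeroth quotient has nilpotent kernel on homotopy
groups. By the Leibniz rule its image contains a $p^i$th power of any given even
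class. This applies to each of the maps
\[ A \otimes V \simeq A \otimes_e (e \otimes V) \ra
   A \otimes_e \pi_0(e \otimes V) \ra A \otimes_e \bR \ra \THH(\bR), \]
and also to the map $\THH(\bR) \otimes V \ra \THH(\bR)$ induced by $V \ra \F_p$,
through which the composite factors. So some $\mu_0^r$ lifts to a class $\mu$ in
$A \otimes V$. The class $\psi\mu - \mu$ is nilpotent, and so is the difference
between $\mu_0^r \otimes 1$ and the image of $\mu$ in $\THH(\bR) \otimes V$. Thus
a $p^i$th power of $\mu$ is a $\psi$-invariant B\"okstedt class.

A further power survives the Atiyah--Hirzebruch spectral sequence for the finite
complex $S((d+1)\lambda)_{h(\T \times \Z)} = \CP^d \times S^1$. We take a lift
$\mu$ of such a power in a degree greater than $b+2d$. Then
$\varphi(a^d\mu) = 0$ by Lemma \ref{lem:nilpotent}, and $\varphi$ is injective in
this degree by Proposition \ref{prop:segal}.
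\end{proof}

\section{Removing the twist} \label{sec:limit}

As $m$ grows, $\psi^{p^m}$ tends to the identity. We express this by means of
ultraproducts, which were introduced to chromatic homotopy theory in \cite{bss}.
Let $\cU$ be a nonprincipal ultrafilter on the natural numbers. For a sequence of
spectra $Z_m$ we write
$Z_\cU = (Z_m)_\cU = \operatorname{colim}_{U \in \cU} \prod_{m \in U} Z_m$. This
functor is exact and lax symmetric monoidal, and it commutes with homotopy
groups.

Let $\Gamma_j = p^{-j}\Z \times \Z$ and
$G_j = C_{p^j} \times \Z \subset \T \times \Z$. We denote their unions by
$\Gamma = \Z[1/p] \times \Z$ and $G = C_{p^\infty} \times \Z$. For $m \geq j$ the
formula $(r,s) \mapsto p^mr+s$ defines compatible homomorphisms $\Gamma_j \ra \Z$
and $G_j \ra \Z/p^m$. Hence $\Gamma$ acts on the ultrapower $e_\cU$, and $G$ acts
on the ultraproduct of any sequence of $\Z/p^m$-spectra. The two meanings of
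$\lambda$ on $G_j$ are connected by the path of characters
$(r,s) \mapsto r + \theta s/p^m$, $0 \leq \theta \leq 1$. These paths are
compatible for different $j$, and we use them to identify the two line bundles.

\begin{prop} \label{prop:comparison}
Let $\widehat X$ be the $p$-completion of $X_\cU$. There is a map of $G$-rings
$c \colon A \ra \widehat X$ with the following properties:
\begin{enumerate}
\item The composite
$A \ra \widehat X \ra (X_m \otimes_e \bR)_\cU \simeq (A \otimes_e \bR)_\cU$ is the
diagonal map of $e$-algebras.
\item The map $c^{tC_p}$ is a $K(n)$-equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\hat e$ be the $p$-completion of $e_\cU$. The group $\Z[1/p]$ acts trivially
on $\pi_*(\hat e/p)$, and it has no higher cohomology with coefficients in an
$\F_p$-vector space with trivial action. So $\hat e^{h\Z[1/p]} \ra \hat e$ is an
equivalence, and the $\Gamma$-action on $\hat e$ is inflated from the quotient
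$\Z$. The diagonal $\Delta \colon e \ra \hat e$ is therefore $\Gamma$-equivariant
if we let $\Z[1/p]$ act trivially on $e$. We compose it with the
$\Gamma$-equivariant map $\hat e \ra \widehat X$ given by the units $e \ra X_m$.
Since $\Gamma \ra G$ is a base change of $\R \times \Z \ra \T \times \Z$, the
adjoint of the composite is a map of $G$-rings $\THH(e) \ra \widehat X$. We let
$c$ be its $p$-completion.

A map of $e$-algebras out of $\THH(e)$ is the same as a loop in the space of ring
maps out of $e$. For $c$ this loop consists of a path from $\Delta$ to
$(\psi^{p^m})_m \circ \Delta$ in $\Map(e,\hat e)$, followed by the tautological
paths in the rings $X_m$. After tensoring with $\bR$ the first path lies in the
discrete space $\Map(e,\bR_\cU)$, so it is the one that defines
\eqref{eq:reduction}. This proves (1).

We have $\widehat X \otimes_e k \simeq (A \otimes_e k)_\cU$. By (1) and the
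finiteness in Lemma \ref{lem:complete}, the cofiber $D$ of $c$ satisfies
$D \otimes_e k = 0$. As $D$ is bounded below, this implies
$D \otimes_e \kappa = 0$. Now $D$ is a $C_p$-equivariant module over
$e^{\otimes p}$. For a perfect $e$-module $M$ the Tate diagonal induces an
equivalence
\[ D^{tC_p} \otimes_e M \simeq (D \otimes_{e^{\otimes p}} M^{\otimes p})^{tC_p}, \]
because both sides are exact in $M$ and agree for $M = e$. For $M = \kappa$ the
right side vanishes, and (2) follows.
\end{proof}

The group $G$ also captures the action of the whole group $\Z/p^m$ on finite
skeleta.

\begin{lem} \label{lem:lens}
Let $i \geq 0$ and $Z_m = S^{i\lambda} \otimes X_m \otimes V$. Then restriction
gives an equivalence
\[ \big(Z_m^{h\Z/p^m}/a^{d+1}\big)_\cU \ra (Z_\cU)^{hG}/a^{d+1}. \]
\end{lem}

\begin{proof}
The map is defined for any sequence of $\Z/p^m$-spectra, and both sides are exact
in the sequence. They are formed from sections over spaces of bounded dimension,
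so in each degree they depend only on a bounded range of homotopy groups.

Suppose first that the $Z_m$ are $\F_p$-vector spaces with trivial action. The
mod $p$ cohomology of the lens space $S((d+1)\lambda)/(\Z/p^m)$ has the basis
$t^r, \xi t^r$ for $0 \leq r \leq d$. Here $t$ is the Euler class of $\lambda$
and $\xi$ is the reduction $\Z/p^m \ra \Z/p$. These classes restrict to the
standard basis of
$H^*(S((d+1)\lambda)_{hG};\F_p) \cong H^*(\CP^d \times S^1;\F_p)$. So the map is an
equivalence in this case.

It remains to show that $\pi_q(X_m \otimes V)$ has a filtration with quotients of
this kind whose length is bounded independently of $m$. The generator of $\Z/p^m$
acts on $X_m = \THH(e;e_\gamma)$ by the map that $\psi$ induces on the cyclic bar
construction. The skeleton filtration therefore reduces the claim to the groups
$\pi_{q-r}(e^{\otimes (r+1)} \otimes V)$ for $0 \leq r \leq q$, which do not
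depend on $m$. On these groups $p$ is nilpotent. So is $\psi - 1$, as one sees
from the Postnikov filtration of each factor $e$, on whose layers $\psi$ acts by
powers of $\ell$.
\end{proof}

\begin{prop} \label{prop:twistednil}
For all sufficiently large $m$ we have $a^d = 0$ in the $\Z/p^m$-spectrum
$X_{m+1}^{tC_p} \otimes V$.
\end{prop}

\begin{proof}
It suffices to prove this for $\cU$-almost all $m$, since every infinite set
belongs to some $\cU$. We apply $c$ to the class $\mu$ of Lemma \ref{lem:mu}. By
Lemma \ref{lem:lens} we obtain classes $\mu_m$ in
$(X_m \otimes V)^{h\Z/p^m}/a^{d+1}$ with $a^d\mu_m = 0$ for almost all $m$. By
Proposition \ref{prop:comparison} (1), almost all of them lift B\"okstedt
classes.

Fix such an $m$ and put $Z = X_{m+1}^{tC_p} \otimes V$. Lemma \ref{lem:unit}
shows that $\varphi(\mu_m)$ is a unit over every point of the lens space, so it
is a unit in $Z^{h\Z/p^m}/a^{d+1}$. Since $a^d\varphi(\mu_m) = 0$, the class
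$a^d$ vanishes modulo $a^{d+1}$. This means that $a^d = a^{d+1}w$ for some
$w \in \pi_0(S^{-\lambda} \otimes Z)^{h\Z/p^m}$. The class $1-aw$ restricts to $1$
in $\pi_0Z$, so it is a unit, and $a^d = 0$.
\end{proof}

We can now follow the argument of \cite[\S 3]{hw}.

\begin{thm} \label{thm:bounded}
For all sufficiently large $m$ the spectrum $\TR_m(e) \otimes V$ has no homotopy
above degree $b+2d$.
\end{thm}

\begin{proof}
Let $F_r$ be the fiber of $\varphi$ on $X_r \otimes V$. For large $r$,
Proposition \ref{prop:twistednil} shows that
$a^d \colon X_r \otimes V \ra S^{d\lambda} \otimes X_r \otimes V$ factors
equivariantly through $S^{d\lambda} \otimes F_r$. The map $a$ induces an
equivalence on Tate constructions for $C_p$. So the map $\can$ on
$(X_r \otimes V)^{hH_r}$ factors through $(S^{d\lambda} \otimes F_r)^{hH_r}$. By
Proposition \ref{prop:segal} it vanishes on homotopy groups in degrees above
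$b+2d$, and in these degrees $\varphi^{hH_r}$ is an isomorphism. Hence
$\varphi - \can$ is an isomorphism in these degrees.
\end{proof}

\section{The Tate construction at height $n$} \label{sec:tate}

In this section we study the $\T \times \Z$-ring
\[ Q = L_{K(n)}A^{tC_p}. \]
Collapsing the circle gives an equivariant ring map $\varepsilon \colon A \ra e$,
where $\T$ acts trivially on $e$. It is a $K(n)$-equivalence, because $E$ is a
$K(n)$-local pro-Galois extension of the sphere \cite[\S\S 5.4, 9.2]{rognes}. So
$\varphi$ induces a map of $\T \times \Z$-rings $E \ra Q$.

\subsection{Duality}
Let $C$ be the cofiber of $\varphi \colon A \ra A^{tC_p}$, and write
$M^\vee = \Hom_e(M,e)$. The next result is a form of the Gorenstein duality for
$\THH$ that Greenlees studied in \cite{greenlees}.

\begin{prop} \label{prop:duality}
There is an integer $\delta$ such that $C \simeq \Sigma^\delta A^\vee$ as
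$A$-modules. The $e$-module $W = \Hom_A(e,C)$ is equivalent to $\Sigma^\delta e$,
and the $\T$-equivariant map $W \ra C$ is a $K(n)$-equivalence.
\end{prop}

\begin{proof}
We write $M_k = M \otimes_e k$. The ring $A_k \simeq k \otimes_{e \otimes k} k$ is
a suspension in augmented $k$-algebras. So $\pi_*A_k$ is a connected graded
commutative Hopf algebra of finite type over a perfect field. By Borel's theorem
\cite[Theorem 7.11]{mm} it is a tensor product of monogenic algebras.

Let $\mu \in \pi_*A_k$ be the image of a B\"okstedt class under the map induced
by $e \otimes V \ra k$. It is not nilpotent, since it maps to a power of $\mu_0$
in $\THH(k)$. It becomes a unit in $(A^{tC_p})_k$ by Lemma \ref{lem:unit}. The
spectrum $C_k$ is a retract of $(C \otimes V)_k$, so it is bounded above by
Proposition \ref{prop:segal}. It follows that $(A^{tC_p})_k \simeq A_k[\mu^{-1}]$
and that $A_k/\mu$ is bounded. Thus $\pi_*A_k$ is finite over $k[\mu]$, and
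\[ \pi_*A_k \cong k[w] \otimes P, \qquad
   \pi_*C_k \cong \big(k[w^{\pm 1}]/k[w]\big) \otimes P, \]
where $P$ is a finite tensor product of truncated polynomial and exterior
algebras. As $P$ satisfies Poincar\'e duality, the top degree $\delta$ of
$\pi_*C_k$ is one-dimensional, and the pairing
$\pi_iA_k \otimes_k \pi_{\delta-i}C_k \ra \pi_\delta C_k$ is perfect for all $i$.

The module $C^\vee$ is complete and $(C^\vee)_k \simeq \Hom_k(C_k,k)$ is
$(-\delta)$-connective. So $C^\vee$ is $(-\delta)$-connective, and a generator of
$\pi_{-\delta}(C^\vee)_k$ lifts to an $e$-linear map $C \ra \Sigma^\delta e$. Its
adjoint $C \ra \Sigma^\delta A^\vee$ is $A$-linear and becomes an equivalence
after tensoring with $k$. Both sides are complete by Lemma \ref{lem:complete}, so
it is an equivalence.

This identifies $W \ra C$ with $\Sigma^\delta\varepsilon^\vee$. Its cofiber is
$\Sigma^\delta J^\vee$, where $J$ is the fiber of $\varepsilon$. Since $J$ is
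$K(n)$-acyclic, $\Hom_e(J,\kappa[u^{-1}])$ vanishes. Therefore
\[ J^\vee \otimes_e \kappa \simeq \Hom_e(J,\kappa)
   \simeq \Sigma^{-1}\Hom_e(J,\kappa[u^{-1}]/\kappa). \]
The last term is bounded above, because $J$ is connective. It vanishes after
inverting $u$, so $J^\vee$ is $K(n)$-acyclic.
\end{proof}

Thus there is a cofiber sequence $E \ra Q \ra \Sigma^\delta E$. We need the
following lemma to control its boundary map on homotopy fixed points.

\begin{lem} \label{lem:kernel}
If $z \in \pi_*A^{h\T}$ satisfies $\varphi(z) = 0$, then $\varepsilon(z) = 0$ in
$\pi_*e^{h\T}$.
\end{lem}

\begin{proof}
We apply the naturality of \eqref{eq:frob} to the map from $\R \ra \T$ to the
identity of $\T$, with trivial action on $e$. It shows that the composite
$A \ra A^{tC_p} \ra e^{tC_p}$ factors equivariantly through the $p$-completion of
the Loday construction $B = BC_p \otimes e$. The map $\varepsilon$ factors through
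it as well.

The augmentation ideal of $B \ra e$ is $1$-connective. Its Andr\'e--Quillen tower
has connectivity tending to infinity, and its layers are the extended powers over
$e$ of $\Sigma^\infty BC_p \otimes L_e$, where $L_e$ is the cotangent complex of
$e$ \cite{kuhntaq}. So each homotopy group of the ideal is killed by a power of
$p$. Hence $B$ is already $p$-complete and $B_\Q \simeq e_\Q$.

The composite $f \colon e \ra B \ra e^{tC_p} \ra E^{tC_p}$ is the Tate-valued
Frobenius, and we claim that it is injective on homotopy groups. It extends to
$E$, so $f(u)$ is a unit. The ring $\pi_0e^{tC_p} = R[[x]]/([p](x)/x)$ is free
over $R$ and $x$ divides $p$ in it, so it embeds in its localization
$\pi_0E^{tC_p}$. Modulo $x$ the map $R \ra \pi_0e^{tC_p}$ induces the Frobenius
of $\bR$, which is injective. Since the target is torsion free, the claim
follows.

So $B_\Q \ra (E^{tC_p})_\Q$ is an equivariant map between spectra with even
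homotopy groups which is injective on these groups. The homotopy fixed point
spectral sequences collapse, so it is injective on $\pi_*(-)^{h\T}$. Hence $z$
vanishes in $\pi_*(B_\Q)^{h\T} \cong \pi_*(e_\Q)^{h\T}$, and this group contains
$\pi_*e^{h\T}$.
\end{proof}

\begin{cor} \label{cor:free}
The ring $\pi_*Q^{h\T}$ is a free module over
$\Lambda_* = \pi_*E^{h\T} = R[[x]][u^{\pm 1}]$ on $1$ and a class of degree
$\delta$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:duality} the generator of $\pi_\delta W$ lifts to
$W^{h\T}$, and the image of a lift is a basis of $\pi_*(L_{K(n)}C)^{h\T}$ over
$\Lambda_*$. The boundary of this lift is a class $z \in \pi_*A^{h\T}$ with
$\varphi(z) = 0$. By Lemma \ref{lem:kernel} its image in $\Lambda_*$ is zero. So
the boundary map of $E^{h\T} \ra Q^{h\T} \ra (L_{K(n)}C)^{h\T}$ vanishes on
homotopy groups.
\end{proof}

\subsection{Detecting the circle transfer}
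Let $y \in \pi_q\bS^{h\T}$. For a unital $H$-spectrum $Z$ and a character
$\chi \colon H \ra \T$ we write $\chi^*y$ for the image of $y$ under
$\bS^{h\T} \ra \bS^{hH} \ra Z^{hH}$. It depends only on the homotopy class of
$B\chi$. For each odd $q > 0$ we choose a class
$z_q \in \pi_{q-1}\Sigma^\infty_+\CP^\infty$ of infinite order, and we let
\[ y_q \in \pi_q\bS^{h\T} \]
be its image under the circle transfer $\Sigma\bS_{h\T} \ra \bS^{h\T}$.

\begin{lem} \label{lem:infinite}
The class $\lambda^*y_q$ has infinite order in $\pi_qE^{h(\T \times \Z)}$.
\end{lem}

\begin{proof}
We take homotopy fixed points for $\Z$ in the cofiber sequence
$\Sigma E_{h\T} \ra E^{h\T} \ra E^{t\T}$. Write $q+1 = 2i$. If a positive multiple
of $\lambda^*y_q$ vanishes, then the same multiple of $z_q$ in
$E_{q-1}(\CP^\infty)$ is the boundary of a $\psi$-invariant class
$fu^i \in \pi_{2i}E^{t\T} = R((x))u^i$. That multiple is not zero, so $f \neq 0$.

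We have $\ell^i\psi(f) = f$ and $i > 0$, so $f$ is not constant. Write
$f = f_0 + p^sg$, where $f_0 \in R$ and where $g$ has constant coefficient zero
and is nonzero modulo $p$. Since $\ell^{p^s} \equiv 1$ modulo $p^{s+1}$, the
reduction $\bar g$ of $g$ is fixed by $\psi^{p^s}$. Let $\mathbb{K}$ be the
fraction field of $\bR$. The valuation of $\bar g$ is not zero, so
$\mathbb{K}((x))$ is a finite extension of the closed subfield generated by
$\mathbb{K}$ and $\bar g$. Hence $\psi$ has finite order on $\mathbb{K}((x))$.
This is impossible, since $\Z_p$ acts faithfully on a formal group of finite
height.
\end{proof}

\begin{prop} \label{prop:detect}
For every $s \geq 0$ there is a $j$ such that $p^s\lambda^*y_q \neq 0$ in
$\pi_qQ^{hG_j}$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:free} the even part $\Lambda'_*$ of $\pi_*Q^{h\T}$ is a
commutative $\Lambda_*$-algebra which is free of rank $r \in \{1,2\}$. Its trace
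$\Lambda'_* \ra \Lambda_*$ commutes with $\psi$ and restricts to multiplication
by $r$ on $\Lambda_*$. By the Gysin sequence the even part of $\pi_*Q^{hC_{p^j}}$
is $\Lambda'_*/[p^j](x)$.

Let $f \in \Lambda_{q+1}$ represent $p^s\lambda^*y_q$ in
$\pi_qE^{h(\T \times \Z)} = \Lambda_{q+1}/(\psi-1)\Lambda_{q+1}$. If this class
vanishes in $Q^{hG_j}$, then
$f \in (\psi-1)\Lambda'_{q+1} + [p^j](x)\Lambda'_{q+1}$. Taking traces gives
\[ rf \in (\psi-1)\Lambda_{q+1} + [p^j](x)\Lambda_{q+1}. \]
The group $\Lambda_{q+1}$ is profinite, so the image of $\psi-1$ is closed, and
$[p^j](x)$ tends to zero. If the class vanished for all $j$, we would get
$rf \in (\psi-1)\Lambda_{q+1}$. This contradicts Lemma \ref{lem:infinite}.
\end{proof}

\section{Telescopic spheres} \label{sec:main}

\subsection{The cyclotomic tower}
We write $L = L_{T(n+1)}$ and recall four results.
\begin{enumerate}
\item For $h,r \geq 1$ there is a $T(h)$-local $(\Z/p^r)^\times$-Galois extension
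$\bS_{T(h)}[\omega_{p^r}]$ of $\bS_{T(h)}$. Its $K(h)$-localization is classified
by the character $\det_\pm$ of the extended Morava stabilizer group, which is the
determinant on the stabilizer group and a sign on the Galois group
\cite[\S 5]{csy}.
\item Cyclotomic redshift \cite[Theorem B and \S 4]{bmcsy} provides an equivalence
of $(\Z/p^r)^\times$-rings
$L\big(K(\bS_{T(n)}) \otimes \bS_{T(n+1)}[\omega_{p^r}]\big)
\simeq LK(\bS_{T(n)}[\omega_{p^r}])$.
\item The functor $LK$ inverts every map of ring spectra that is an equivalence
for both $T(n)$ and $T(n+1)$ \cite{lmmt,cmnn}. As $n \geq 1$, this applies to
connective covers.
\item If $Z$ is an $L_n^f$-local spectrum with $C_p$-action, then $Z^{tC_p}$ is
$T(n)$-acyclic, and hence $K(n)$-acyclic \cite{kuhn}; see also \cite[\S 4]{cmnn}.
\end{enumerate}

Let $g = \det_\pm(\psi) = \ell^{\pm n}$ and let $\nu$ be the $p$-adic valuation
of $g-1$. Then $g$ generates a subgroup $\Z/p^m$ of $(\Z/p^{m+\nu})^\times$. We
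consider the $\Z/p^m$-rings
\[ S_m = \bS_{T(n+1)}[\omega_{p^{m+\nu}}] \quad \text{and} \quad
   B_m = \tau_{\geq 0}\bS_{T(n)}[\omega_{p^{m+\nu}}]. \]
By (1) and our choice of $k$ there is a $\Z$-equivariant ring map $B_m \ra e$.
Together with (2), (3) and Lemma \ref{lem:trace} it gives unital
$\Z/p^m$-equivariant maps
\begin{equation} \label{eq:zigzag}
S_m \ra LK(B_m) \ra L\TR_m(e) \leftarrow \TR_m(e) \ra X_m,
\end{equation}
where $\TR_m(e)$ receives its unit from $K(B_m)$. We invert the backward map with
a Tate construction. The use of Tate constructions to pass between adjacent
heights in K-theory goes back to \cite{cmnn,yuan}.

\begin{prop} \label{prop:map}
There is a unital $G/C_p$-equivariant map $(S_\cU)^{tC_p} \ra Q$.
\end{prop}

\begin{proof}
Put $Y_m = \TR_m(e)$. We first bound the fiber of $Y_m \ra L^f_{n+1}Y_m$, as in
\cite{mr}. Let $I$ be the fiber of the unit $\bS_{(p)} \ra V$ and let $\mathbb{D}$
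denote the $p$-local Spanier--Whitehead dual. The map
$V \ra V \otimes \mathbb{D}I$ is null, and the fiber of
$\bS_{(p)} \ra \operatorname{colim}_s \mathbb{D}I^{\otimes s}$ has an exhaustive
filtration with quotients $\mathbb{D}V \otimes \mathbb{D}I^{\otimes s}$. So this
colimit is $L^f_{n+1}\bS$. The spectra $\mathbb{D}V$ and $\mathbb{D}I$ have cells
in nonpositive degrees, and $\mathbb{D}V$ is a retract of $V \otimes \mathbb{D}V$.
By Theorem \ref{thm:bounded} the fiber of $Y_m \ra L^f_{n+1}Y_m$ therefore has no
homotopy above degree $b+2d$ for large $m$.

The fiber of $L^f_{n+1}Y_m \ra LY_m$ is $L^f_n$-local, and $L^f_n$-local spectra
are closed under products and filtered colimits. Hence the fiber of
$Y_\cU \ra (LY_m)_\cU$ is an extension of an $L^f_n$-local $G$-spectrum by one
that is bounded above. The Tate construction of the former is $K(n)$-acyclic by
(4). For the latter, both the homotopy orbits and the homotopy fixed points are
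$K(n)$-acyclic, since all spectra that are bounded above are. So the
ultraproduct of \eqref{eq:zigzag} yields
\[ (S_\cU)^{tC_p} \ra L_{K(n)}\big((LY_m)_\cU\big)^{tC_p}
   \simeq L_{K(n)}(Y_\cU)^{tC_p} \ra L_{K(n)}\widehat X^{tC_p} \simeq Q, \]
where the last equivalence is Proposition \ref{prop:comparison} (2).
\end{proof}

\subsection{Torsion and rank}
The homotopy fixed points of $\bS_{T(h)}[\omega_{p^r}]$ are $\bS_{T(h)}$. So every
character $\chi \colon (\Z/p^r)^\times \ra \T$ gives a class
$\chi^*y_q \in \pi_q\bS_{T(h)}$.

\begin{thm} \label{thm:main}
Let $p$ be any prime, let $h \geq 2$ and let $q > 0$ be odd. The classes
$\chi^*y_q \in \pi_q\bS_{T(h)}$ have finite order, and their orders are unbounded
as $r$ and $\chi$ vary.
\end{thm}

\begin{proof}
For a finite group $H$ and $q>0$ the group $\pi_q\bS^{hH}$ is finite by the Segal
conjecture \cite{carlsson}. So each class has finite order, and this order is a
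power of $p$.

Put $n = h-1$ and suppose that $y = p^sy_q$ satisfies $\chi^*y = 0$ for all
$\chi$. The character $p\lambda$ of $\Z/p^m$ extends to $(\Z/p^{m+\nu})^\times$,
so $(p\lambda)^*y = 0$ in $S_m^{h\Z/p^m}$ for every $m$. Fix $j \geq 0$. By
restriction, $(p\lambda)^*y$ vanishes in the homotopy fixed points of $G_{j+1}$ on
$\prod_{m>j}S_m$, and hence in $(S_\cU)^{hG_{j+1}}$. By Proposition
\ref{prop:map} it vanishes in $Q^{h(G_{j+1}/C_p)}$. Our identification
$\T/C_p \cong \T$ turns $G_{j+1}/C_p$ into $G_j$ and $p\lambda$ into $\lambda$.
Thus $\lambda^*y = 0$ in $Q^{hG_j}$ for all $j$, which contradicts Proposition
\ref{prop:detect}.
\end{proof}

\begin{cor} \label{cor:rational}
For every prime $p$, every $h \geq 2$ and every odd $q > 0$ the $\Q_p$-vector
space $\Q \otimes \pi_q\bS_{T(h)}$ has uncountable dimension. In particular,
$\bS_{T(h)} \ra \bS_{K(h)}$ is not a rational equivalence.
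\end{cor}

\begin{proof}
The spectrum $\bS_{T(h)}$ is $p$-complete. So the classes $\chi^*y_q$ define a map
$M \ra \pi_q\bS_{T(h)}$ from the $p$-completion $M$ of the free $\Z_p$-module on
the characters. Its kernel $N$ is derived $p$-complete and torsion free, hence
$p$-adically complete. Thus $N[1/p] \ra M[1/p]$ is a continuous injection of
Banach spaces over $\Q_p$, and its cokernel embeds in
$\Q \otimes \pi_q\bS_{T(h)}$. The image is dense, because the classes have finite
order. The map is not surjective: otherwise the open mapping theorem would give
$p^sM \subset N$ for some $s$, contrary to Theorem \ref{thm:main}.

Suppose that the cokernel has finite or countable dimension, and write an
algebraic complement of the image as an increasing union of finite-dimensional
subspaces $P_i$. By Baire's theorem one of the injections
$N[1/p] \oplus P_i \ra M[1/p]$ has nonmeagre image. By the open mapping theorem it
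is then an isomorphism of Banach spaces. So the image of $N[1/p]$ is closed as
well as dense, a contradiction. The last claim follows because
$\Q \otimes \pi_q\bS_{K(h)} = 0$ for $q > 0$ \cite{bssw}.
\end{proof}

\begin{rem}
The rationalization of $L^f_i\bS^\wedge_p$ is one-dimensional over $\Q_p$. So
Corollary \ref{cor:rational} shows that for $h \geq 2$ the $\bS^\wedge_p$-module
$L^f_{h-1}\bS_{T(h)}$ does not lie in the thick subcategory generated by the
modules $L^f_i\bS^\wedge_p$. This rules out the telescopic analogue of the strong
chromatic splitting conjecture, even up to extensions. Our method gives only a
lower bound for $\Q \otimes \pi_*\bS_{T(h)}$, and it says nothing about even or
negative degrees.
\end{rem}

\begin{thebibliography}{BMCSY25}

\bibitem[BSS20]{bss}
T.~Barthel, T.~M. Schlank and N.~Stapleton, \emph{Chromatic homotopy theory is
asymptotically algebraic}, Invent. Math. \textbf{220} (2020).

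\bibitem[BSSW24]{bssw}
T.~Barthel, T.~M. Schlank, N.~Stapleton and J.~Weinstein, \emph{On the
rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem[BMCSY25]{bmcsy}
S.~Ben-Moshe, S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Descent and
cyclotomic redshift for chromatically localized algebraic K-theory}, J. Amer.
Math. Soc. \textbf{38} (2025).

\bibitem[Bur22]{burklund}
R.~Burklund, \emph{Multiplicative structures on Moore spectra},
arXiv:2203.14787.

\bibitem[BHLS23]{bhls}
R.~Burklund, J.~Hahn, I.~Levy and T.~M. Schlank, \emph{K-theoretic
counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[Car84]{carlsson}
G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring
conjecture}, Ann. of Math. (2) \textbf{120} (1984).

\bibitem[CSY24]{csy}
S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Chromatic cyclotomic
extensions}, Geom. Topol. \textbf{28} (2024).

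\bibitem[CMNN24]{cmnn}
D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, \emph{Descent and vanishing in
chromatic algebraic K-theory via group actions on ring spectra}, Ann. Sci.
\'Ec. Norm. Sup\'er. (4) \textbf{57} (2024).

\bibitem[DM17]{dm}
B.~I. Dundas and M.~Morrow, \emph{Finite generation and continuity of
topological Hochschild and cyclic homology}, Ann. Sci. \'Ec. Norm. Sup\'er. (4)
\textbf{50} (2017).

\bibitem[Gre16]{greenlees}
J.~P.~C. Greenlees, \emph{Ausoni--B\"okstedt duality for topological Hochschild
homology}, J. Pure Appl. Algebra \textbf{220} (2016).

\bibitem[HW22]{hw}
J.~Hahn and D.~Wilson, \emph{Redshift and multiplication for truncated
Brown--Peterson spectra}, Ann. of Math. (2) \textbf{196} (2022).

\bibitem[KMN23]{kmn}
A.~Krause, J.~McCandless and T.~Nikolaus, \emph{Polygonic spectra and TR with
coefficients}, arXiv:2302.07686.

\bibitem[Kuh04]{kuhn}
N.~J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial
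functors}, Invent. Math. \textbf{157} (2004).

\bibitem[Kuh06]{kuhntaq}
N.~J. Kuhn, \emph{Localization of Andr\'e--Quillen--Goodwillie towers, and the
periodic homology of infinite loopspaces}, Adv. Math. \textbf{201} (2006).

\bibitem[LMMT24]{lmmt}
M.~Land, A.~Mathew, L.~Meier and G.~Tamme, \emph{Purity in chromatically
localized algebraic K-theory}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[LM12]{lm}
A.~Lindenstrauss and R.~McCarthy, \emph{On the Taylor tower of relative
K-theory}, Geom. Topol. \textbf{16} (2012).

\bibitem[LRZ24]{lrz}
A.~Lindenstrauss, B.~Richter and F.~Zou, \emph{Loday constructions of Tambara
functors}, arXiv preprint (2024).

\bibitem[MR99]{mr}
M.~Mahowald and C.~Rezk, \emph{Brown--Comenetz duality and the Adams spectral
sequence}, Amer. J. Math. \textbf{121} (1999).

\bibitem[Mat21]{mathew}
A.~Mathew, \emph{On $K(1)$-local TR}, Compos. Math. \textbf{157} (2021).

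\bibitem[MM65]{mm}
J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of
Math. (2) \textbf{81} (1965).

\bibitem[NS18]{ns}
T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math.
\textbf{221} (2018).

\bibitem[Rav84]{rav}
D.~C. Ravenel, \emph{Localization with respect to certain periodic homology
theories}, Amer. J. Math. \textbf{106} (1984).

\bibitem[Rog08]{rognes}
J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math.
Soc. \textbf{192} (2008).

\bibitem[Yua21]{yuan}
A.~Yuan, \emph{Examples of chromatic redshift in algebraic K-theory},
arXiv:2111.10837.

\end{thebibliography}
\end{document}
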